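\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,cite,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\bP}{\mathbf P}
\newcommand{\lo}{{\mathrm{lo}}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Growth of Sobolev norms for KdV type equations]{Subpolynomial growth of Sobolev norms for KdV type equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the higher Sobolev norms of solutions to KdV type equations on the real line, with a dispersion relation of order greater than two. For the quadratic nonlinearity, and for all powers of degree at least four, we prove that a bound for the energy norm implies that the higher norms grow no faster than $\exp(C\sqrt{\log t})$. We assume no smallness, spatial localization or complete integrability. The result applies to all smooth solutions of the quartic and the defocusing generalized KdV equations, and of the dispersion generalized Benjamin--Ono, Benjamin and Kawahara equations.
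\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the transfer of energy to high frequencies in Korteweg--de Vries type flows on the real line. We consider real valued solutions to
\begin{equation}\label{eq}
u_t-p(D)u_x+\iota u^{k-1}u_x=0,\qquad u(0)=u_0,
\end{equation}
where $k\geq2$ is an integer, $\iota=\pm1$, and the phase velocity is a finite sum with real coefficients,
\begin{equation}\label{p}
p(\xi)=|\xi|^\alpha+\sum_l a_l|\xi|^{\alpha_l},\qquad \alpha>1,\quad 0<\alpha_l<\alpha .
\end{equation}
The choice $p=\xi^2$ gives the generalized KdV equations. With $k=2$, the family contains the dispersion generalized Benjamin--Ono equations $p=|\xi|^\alpha$, as well as two models for long waves with surface tension, the Benjamin equation $p=\xi^2+a|\xi|$ and the Kawahara equation $p=\xi^4+a\xi^2$.

The flow conserves the quantities
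\[
\int u^2\,dx,\qquad \int \frac12 u\,p(D)u-\frac{\iota}{k(k+1)}u^{k+1}\,dx .
\]
By the Gagliardo--Nirenberg inequality, these control the energy norm $H^{\alpha/2}$ in the subcritical and in the defocusing case, that is, if
\begin{equation}\label{coercive}
k<2\alpha+1,\qquad\text{or}\qquad \iota=-1\ \text{ and $k$ is odd}.
\end{equation}
Outside of the integrable cases, no conservation law is available for the higher norms. Their growth measures how quickly energy can reach small scales.

The quantitative study of this growth goes back to Bourgain~\cite{B1}, who obtained polynomial upper bounds for periodic Schr\"odinger and generalized KdV equations. Staffilani~\cite{St} lowered the exponents and also treated the generalized KdV equations on the line. Further refinements, mostly for Schr\"odinger equations, came from the $I$-method and from modified energies, see \cite{So,CKO,PTV}. These arguments iterate a local in time estimate, and produce a power of $t$ which increases with the regularity. The growth is expected to be slower than any power of $t$; we refer to \cite{B3} for a discussion of this circle of problems, and to \cite{B2} for such a bound in a linear setting. For \eqref{eq}, we know of bounds of this strength only when the equation is integrable, or when the asymptotic behavior of the solution is already understood, for instance through scattering. For large data this behavior is out of reach in general, as the solution may contain solitary waves and other coherent structures.

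Our aim is to prove a subpolynomial bound with no information on the asymptotics. The main result is the following.

\begin{theorem}\label{t:main}
Let $p$ be as in \eqref{p}, let $k=2$ or $k\geq4$, and let $s\geq\alpha/2$. Let $u\in C([0,T];H^\infty)$ be a solution to \eqref{eq} with
\[
\|u_0\|_{H^s}+\sup_{t\in[0,T]}\|u(t)\|_{H^{\alpha/2}}\leq E .
\]
Then there are constants $C=C(p,k,s,E)$ and $\delta=\delta(p)>0$ so that for $t\in[0,T]$ the following hold:

a) The solution satisfies
\begin{equation}\label{main-a}
\|u(t)\|_{H^s}\leq Ce^{C\sqrt{\log(3+T)}} .
\end{equation}

b) For all $N\geq Ce^{C\sqrt{\log(3+T)}}$ we have
\begin{equation}\label{main-b}
\|1_{|D|\geq2N}\,u(t)\|_{H^s}\leq C\|1_{|D|\geq N}\,u_0\|_{H^s}+N^{-\delta}.
\end{equation}
\end{theorem}

Part (b) locates the possible growth: above a threshold frequency which is subpolynomial in $T$, essentially no energy arrives. When the conservation laws are coercive the result is unconditional.

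\begin{theorem}\label{t:global}
Let $p$ be as in \eqref{p}, let $k=2$ or $k\geq4$, and assume \eqref{coercive}. Then each $u_0\in H^\infty$ generates a global solution, and for all $s\geq\alpha/2$ we have
\[
\|u(t)\|_{H^s}\leq Ce^{C\sqrt{\log(3+|t|)}},\qquad t\in\R,
\]
where $C$ depends only on $p$, $k$, $s$ and $\|u_0\|_{H^s}$.
\end{theorem}

This covers the quartic KdV equation, the defocusing generalized KdV equations with $k=5,7,\dots$, and all the quadratic models listed above. We do not treat cubic nonlinearities, the range $\alpha\leq1$, or the periodic problem. We also leave open whether the norms in fact stay bounded.

Our starting point is the modified energy method of Hunter--Ifrim--Tataru--Wong~\cite{HITW}, in the form given to it by Harrop-Griffiths, Ifrim and Tataru~\cite{HIT} for finite depth gravity waves. There the normal form transformation is singular at zero frequency, but the singularity cancels in the symmetrized energy. The same happens for \eqref{eq} with $k=2$. We use this cancellation at the level of densities, and we need it all the way down to frequency zero, since we have no bound for the time integral of an uncorrected cubic term. Energy corrections for KdV originate in the $I$-method \cite{CKSTT1}, and have been used in the local theory for dispersive Burgers equations by Molinet--Pilod--Vento~\cite{MPV1,MPV2}.

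The remaining errors are estimated by means of interaction Morawetz identities \cite{CKSTT2,PV}. Here we follow Ifrim and Tataru \cite{IT1,IT2,IT4}, who studied small solutions to cubic flows. From them we take the frequency localized density--flux identities, the bilinear $L^2$ norms with translations, and the use of a defocusing sign to recover the $L^6$ norm.

Compared with these works, the difficulty is that our solutions are large and need not disperse. This is handled in three steps. First, the low frequencies enter only as a single block, through a density obtained from the exact conservation law for $u^2$. High frequency waves cross this block transversally, much as in Kato's smoothing effect \cite{K}. Second, for $k=2$ the effective cubic interaction at high frequency is defocusing when $\alpha>1$. The sign in question is the one which governs the modulational stability of small periodic waves \cite{J}. Third, we cannot hope for space-time bounds which are uniform in $T$ at a fixed frequency, because a solitary wave carries its high frequency tail along with it. Instead we prove a recursion, in which the space-time norms above frequency $\lambda$ are controlled by the same norms above a fixed fraction of $\lambda$, with a gain of a power of $\lambda$. After about $\sqrt{\log T}$ steps the dependence on $T$ disappears.

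The paper proceeds as follows. Section~\ref{s:norms} introduces the control norms and states the recursion. The next three sections deal with the case $k=2$: the normal forms are computed in Section~\ref{s:nf}, the modified densities in Section~\ref{s:dens}, and the interaction estimates are proved in Section~\ref{s:mor}. Section~\ref{s:high} covers the higher powers, and Section~\ref{s:proof} completes the proofs. The multilinear bounds used along the way are collected in the Appendix.

\section{Frequency windows and control norms}\label{s:norms}

\subsection{Multilinear forms}
If the symbol $a(\xi_1,\dots,\xi_n)$ is the Fourier transform of a finite measure $\mu$, we set
\[
a[f_1,\dots,f_n](x)=\int\prod_{l}f_l(x-y_l)\,d\mu(y),
\]
and call $\|a\|=|\mu|(\R^n)$ the \emph{size} of this form. The size is submultiplicative, and does not increase if $a$ is composed with a linear map. A bump function adapted to a parallelepiped has size $O(1)$. When the inputs are frequency localized, we insert cutoffs in the symbol without comment. We abbreviate $a[u]=a[u,\dots,u]$; this depends only on the symmetrization of $a$. We also write
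\[
\omega(\xi)=\xi p(\xi),\qquad \Omega_n=\sum_l\omega(\xi_l),\qquad \Xi=\sum_l\xi_l .
\]
Along the flow we have
\[
\partial_ta[u]=(i\Omega_na)[u]+\cN a[u],\qquad \partial_xa[u]=(i\Xi a)[u],
\]
where $\cN a[u]$ is obtained by substituting $-\iota\partial_x(u^k)/k$ in each slot in turn.

For bilinear forms, $m\la f,g\ra$ denotes the form with symbol $m(\xi,\eta)$ applied to $f$ at frequency $\xi$ and to $\bar g$ at frequency $-\eta$. The linear part of $\partial_tm\la u,u\ra$ is then $\partial_x(Vm)\la u,u\ra$, where
\[
V(\xi,\eta)=\frac{\omega(\xi)-\omega(\eta)}{\xi-\eta}=\int_0^1\omega'(\eta+\tau(\xi-\eta))\,d\tau .
\]

The function $p$ is not smooth at the origin, so we need a slightly larger class of symbols. Given a frequency $\lambda$, we call a symbol $a(\zeta,\xi')$ \emph{conormal} in $\zeta$ if it is supported where $|\zeta|+|\xi'|\lesssim\lambda$, and is a smooth function, with uniform bounds, of $\zeta/\lambda$, $\xi'/\lambda$, $|\zeta/\lambda|^\alpha$ and the $|\zeta/\lambda|^{\alpha_l}$. This class is preserved by $\zeta\partial_\zeta$ and $\lambda\partial_{\xi'}$. We set
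\[
\theta=\tfrac12\min\{1,\alpha_1,\alpha_2,\dots\},\qquad \|a\|_\theta=\int(1+\lambda|y|)^\theta\,d|\mu|(y).
\]
A conormal symbol satisfies $\|a\|_\theta\lesssim1$. Indeed, after subtracting a smooth symbol, its dyadic piece at $|\zeta|\approx2^{-n}\lambda$ is a bump of height $O(2^{-2\theta n})$, whose kernel is concentrated in $\lambda|y|\lesssim2^n$.

\subsection{Windows}
We fix small constants $c,\kappa>0$, depending only on $p$ and $k$, with $c,\kappa\leq10^{-4}/k$. We let $\lambda_j=e^{\kappa j}$, and let $J$ be the least integer with $e^{-\kappa J}\leq c$. Choose $\phi\in C_0^\infty(-1,1)$ so that $\phi\geq0$, the function $\phi^{1/3}$ is smooth, and $\sum_j\phi(\cdot-j)=1$. We define
\[
\phi_j(\xi)=1_{\xi>0}\,\phi(\kappa^{-1}\log\xi-j),\qquad v_j=\phi_j(D)u,\qquad S_ju=u-\sum_{i>j}(v_i+\bar v_i).
\]
The functions $v_j$ and $\bar v_j$ will be called \emph{windows}. The symbol $S_j(\xi)$ equals $1$ for $|\xi|\leq\lambda_j$ and vanishes for $|\xi|\geq\lambda_{j+1}$.

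We work only at frequencies above a large constant $\lambda_*=\lambda_*(p,k)$. In that range the lower order terms in \eqref{p} are negligible, in the sense that on the scale $\lambda$ the function $\omega$ is close to $\xi^{1+\alpha}$ in the $C^\infty$ topology, on any fixed compact subset of $(0,\infty)$.

\subsection{Control norms}
Until Section~\ref{s:proof} we fix $\sigma\geq\alpha/2$ and a solution $u\in C([0,T];H^\infty)$ with
\begin{equation}\label{K}
\sup_{t\in[0,T]}\|u(t)\|_{H^\sigma}\leq K,\qquad K\geq2 .
\end{equation}
Implicit constants may depend on $p,k,\sigma$, and polynomially on $K$, but never on $T$. Since $\sigma>\frac12$, we have
\[
\|u\|_{L^\infty}\lesssim1,\qquad \|v_j\|_{L^\infty L^2}\lesssim\lambda_j^{-\sigma},\qquad\|v_j\|_{L^\infty}\lesssim\lambda_j^{\frac12-\sigma}.
\]
Here and below, $L^q$ norms are taken over $[0,T]\times\R$ unless otherwise indicated. With $f^y=f(\cdot+y)$, our control norms are
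\begin{align*}
X_j&=\lambda_j^{\sigma+\frac\alpha2}\sup_{y\in\R}\Big(\|v_j\,S_{j-J}u^y\|_{L^2}+\lambda_j^{-1}\max_{j-J<i\leq j}\|\partial_x(v_j\bar v_i^y)\|_{L^2}\Big),\\
Y_j&=\lambda_j^{\sigma-\frac\alpha2}\|v_j\|_{L^6}^3\quad\text{if }k=2,\qquad Y_j=0\quad\text{if }k\geq4,
\end{align*}
together with
\[
Y(\lambda)=\sup_{\lambda_j\geq\lambda}Y_j,\qquad Z(\lambda)=\sup_{\lambda_j\geq\lambda}(X_j+Y_j).
\]
These are finite because $u$ is smooth. H\"older's inequality gives the crude bound
\begin{equation}\label{crude}
(X_j+Y_j)^2\lesssim T\lambda_j^\alpha,\qquad\lambda_j\geq1 .
\end{equation}
Most of the paper is taken up by the proof of the following.

\begin{proposition}\label{p:key}
Let $\gamma=\min\{\theta/2,\alpha-1\}$, and let $\lambda,\lambda_j\geq\lambda_*$.

a) The control norms satisfy
\begin{equation}\label{recursion}
Z(\lambda)^2\lesssim1+Z(c^6\lambda)+\lambda^{-\gamma/2}Z(c^6\lambda)^2 .
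\end{equation}

b) For $t\in[0,T]$ we have
\begin{equation}\label{increment}
\Big|\|v_j(t)\|_{L^2_x}^2-\|v_j(0)\|_{L^2_x}^2\Big|\lesssim\lambda_j^{1-\alpha-2\sigma}\big(1+Z(c\lambda_j)^2\big).
\end{equation}
\end{proposition}

\section{Normal forms}\label{s:nf}

In this section and the next two we take $k=2$, and after changing the sign of $u$ we assume that $\iota=1$. We fix a frequency $\lambda$ and a \emph{window symbol} $m$ at frequency $\lambda$. By this we mean a real symmetric function $m(\xi,\eta)$, supported in $[0.99\lambda,1.01\lambda]^2$, with $\partial^\beta m=O(\lambda^{-|\beta|})$. The goal is to remove the cubic terms, and part of the quartic terms, from $\partial_tm\la u,u\ra$.

Let $\psi$ be an even cutoff which equals $1$ for $|\xi|\leq\lambda/20$ and vanishes for $|\xi|\geq\lambda/10$, and set $u_<=\psi(D)u$. Let $\chi$ be a cutoff which equals $1$ on $[0.99\lambda,1.01\lambda]$ and is supported in $[0.98\lambda,1.02\lambda]$. Then
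\[
\chi(D)u^2=\chi(D)\big(2u_<u+(u-u_<)^2\big).
\]
The two terms on the right are treated differently.

\subsection{Interactions away from zero frequency}
For the second term we use a normal form transformation. With $\xi=\xi_1+\xi_2$, let
\[
b(\xi_1,\xi_2)=\frac{\xi\,\chi(\xi)(1-\psi(\xi_1))(1-\psi(\xi_2))}{2(\omega(\xi)-\omega(\xi_1)-\omega(\xi_2))},\qquad B=b[u,u].
\]
If $|\xi_1|\approx|\xi_2|\approx\lambda$, then the denominator has size $\lambda^{1+\alpha}$, by the strict superadditivity of $\xi^{1+\alpha}$. If $|\xi_1|\approx\nu\gg\lambda$, then it equals $2\xi(p(\xi)-V(\xi_1,\xi_1-\xi))$. In both cases the dyadic piece $|\xi_1|\approx\nu$ of $b$ is a bump of height $\nu^{-\alpha}$, on the scales $(\lambda,\nu)$ in the variables $(\xi,\xi_1)$. Since $\alpha>1$, summation in $\nu$ yields
\begin{equation}\label{b}
\|b\|\lesssim\lambda^{-\alpha},\qquad\|\xi_2b\|\lesssim\lambda^{1-\alpha}.
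\end{equation}
The normal form variable $w=\chi(D)u-B$ solves
\begin{equation}\label{w}
w_t-i\omega(D)w=-\chi(D)\partial_x(u_<u)-\cC,\qquad \cC=-b[u,\partial_xu^2],
\end{equation}
where $\cC$ is a cubic form of size $\lambda^{1-\alpha}$.

\subsection{Interactions with low frequencies}
The normal form which would remove $\partial_x(u_<u)$ has a pole at zero frequency. As in \cite{HIT}, we correct the density instead. The corresponding cubic source is $-2\Re m\la\partial_x(u_<u),u\ra$. We denote its three frequencies by $(\zeta,\xi,-\eta)$, so that $\Xi=\zeta+\xi-\eta$. Its symbol is
\[
\psi(\zeta)\big(-i(\xi+\zeta)m(\xi+\zeta,\eta)+i(\eta-\zeta)m(\xi,\eta-\zeta)\big)=\psi(\zeta)\big(-i\Xi\,m(\xi,\eta)+i\zeta\,s(\zeta,\xi,\eta)\big),
\]
where
\[
s=m(\xi,\eta)-\int_0^1\partial_\xi(\xi m)(\xi+\tau\zeta,\eta)+\partial_\eta(\eta m)(\xi,\eta-\tau\zeta)\,d\tau .
\]
Thus, modulo a total derivative, the sum of the two conjugate terms has a factor $\zeta$. This matches the resonance function
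\[
\Omega_3=\Xi\,V(\xi,\eta)-\zeta\big(V(\xi,\eta)-p(\zeta)\big).
\]
On the support of $\psi s$ we have $\xi,\eta\in[0.89\lambda,1.11\lambda]$ and $V-p(\zeta)\approx\lambda^\alpha$. We may therefore define
\begin{equation}\label{d}
d(\zeta,\xi,\eta)=\frac{\psi(\zeta)s(\zeta,\xi,\eta)}{V(\xi,\eta)-p(\zeta)},
\end{equation}
and $\lambda^\alpha d$ is conormal in $\zeta$. The density $d[u]$ is real, and
\begin{equation}\label{d-id}
\partial_td[u]-2\Re m\la\partial_x(u_<u),u\ra=\partial_x(Vd-\psi m)[u]+\cN d[u].
\end{equation}

\subsection{The quartic correction}
Combining \eqref{w} and \eqref{d-id} we arrive at
\begin{equation}\label{cubic-id}
\partial_t\big(m\la w,w\ra+d[u]\big)=\partial_x\big((Vm)\la w,w\ra+(Vd-\psi m)[u]\big)+R[u]+2\Re m\la\cC,B\ra,
\end{equation}
where $R$ is the symmetrized symbol of the quartic form
\begin{equation}\label{R}
R[u]=2\Re m\la\partial_x(u_<u),B\ra-2\Re m\la\cC,u\ra+\cN d[u].
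\end{equation}
It has size $\lambda^{1-\alpha}$, and on its support at least one of the $|\xi_l|$ belongs to $[0.8\lambda,1.2\lambda]$. The symbol $R$ is purely imaginary and $R[u]$ is real, so $R$ is odd.

Let $\Pi$ be an even cutoff which equals $1$ for $\lambda/10\leq|\xi|\leq10\lambda$ and is supported in $\lambda/20\leq|\xi|\leq20\lambda$. We set $R_0=R\prod_l\Pi(\xi_l)$. Then
\begin{equation}\label{ratio}
\max_l|\xi_l|\geq8\min_l|\xi_l|\qquad\text{on the support of }R-R_0 .
\end{equation}

\begin{lemma}\label{l:division}
There are real even symbols $e,f$, depending linearly on $m$ and supported where all $|\xi_l|\in[\lambda/40,40\lambda]$, so that
\begin{equation}\label{division}
R_0+i\Omega_4e=i\Xi f,\qquad\|e\|_\theta\lesssim\lambda^{-2\alpha},\qquad\|f\|_\theta\lesssim\lambda^{-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{R}, the symbol $\lambda^\alpha R_0$ is a finite sum of smooth bumps of height $\lambda$ and of terms $\zeta a$, where $\zeta$ is the sum of two of the frequencies and $a$ is conormal in $\zeta$. The latter terms come from the low frequency slot in $\cN d$. First derivatives of $\zeta a$ are again conormal, so $\|\nabla R_0\|_\theta\lesssim\lambda^{-\alpha}$.

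\medskip
{\em 1. Division on the hyperplane $\Xi=0$.} If three of the frequencies have the same sign, then $|\Omega_4|\approx\lambda^{1+\alpha}$ by superadditivity. Otherwise, up to a permutation, the frequencies are
\[
(\xi,\ -(\xi-h),\ \xi-h-q,\ -(\xi-q)),
\]
with signs $(+,-,+,-)$, and
\begin{equation}\label{Omega4}
\Omega_4=hqG,\qquad G=\int_0^1\!\!\int_0^1\omega''(\xi-\tau h-\tau'q)\,d\tau d\tau'\approx\lambda^{\alpha-1}.
\end{equation}
If $h=0$ or $q=0$, then changing the signs of all four frequencies amounts to a permutation. As $R_0$ is symmetric and odd, it vanishes there. Hence the part of $R_0$ with this sign pattern satisfies
\[
\frac{R_0}{hq}=\int_0^1\!\!\int_0^1(\partial_h\partial_qR_0)(\xi,\tau h,\tau'q)\,d\tau d\tau' .
\]
Here the terms $\zeta a$ can be singular only if $\zeta=\pm h$ or $\zeta=\pm q$, so only one of the two derivatives acts on the singular variable. It follows that $\|\partial_h\partial_qR_0\|_\theta\lesssim\lambda^{-1-\alpha}$. In all cases, the function $e_0=iR_0/\Omega_4$ on the hyperplane satisfies $\|e_0\|_\theta\lesssim\lambda^{-2\alpha}$.

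\medskip
{\em 2. Extension.} We view $e_0$ as a function of $(\xi_2,\xi_3,\xi_4)$, and set $e=\tilde\Pi(\xi_1)e_0$, where $\tilde\Pi$ is an even cutoff which equals $1$ on the support of $\Pi$. Then $R_0+i\Omega_4e$ vanishes when $\Xi=0$, and its $\xi_1$ derivative has $\|\cdot\|_\theta$ norm $O(\lambda^{-\alpha})$. We conclude by taking
\[
f=-i\int_0^1\partial_1(R_0+i\Omega_4e)(\xi_1-\tau\Xi,\xi_2,\xi_3,\xi_4)\,d\tau .\qedhere
\]
\end{proof}

\section{The modified densities}\label{s:dens}

\subsection{The density of a window}
Let $\bP$ be a smooth projection to the frequencies $|\xi|\leq\lambda/1000$, whose symbol equals $1$ on the middle half of this interval. We define
\begin{equation}\label{sharp}
\begin{aligned}
m^\sharp&=m\la w,w\ra+d[u]+e[u],\\
F_m&=(Vm)\la w,w\ra+(Vd-\psi m)[u]+f[u]+\partial_x^{-1}(1-\bP)R_1,\\
Q_m&=\bP R_1,
\end{aligned}
\end{equation}
where
\[
R_1=(R-R_0)[u]+2\Re m\la\cC,B\ra+\cN e[u].
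\]

\begin{proposition}\label{p:window}
For each window symbol $m$ at frequency $\lambda$ we have
\begin{equation}\label{df}
\partial_tm^\sharp=\partial_xF_m+Q_m,
\end{equation}
with the following properties:

a) The difference $m^\sharp-m\la u,u\ra$ is a sum of forms of degree $n=3,4$ and size $\lambda^{\alpha(2-n)}$. The difference $F_m-(Vm)\la u,u\ra$ is a sum of forms of degree $n=3,4,5$ and size $\lambda^{\alpha(3-n)}$. All of them are supported where $\max|\xi_l|\geq\lambda/40$, and the cubic ones where $\min|\xi_l|\lesssim\lambda$.

b) We have
\begin{equation}\label{Q}
\|m^\sharp-m\la u,u\ra\|_{L^\infty L^1}\lesssim\lambda^{-\alpha-2\sigma},\qquad\|Q_m\|_{L^1}\lesssim\lambda^{1-\alpha-2\sigma}Z(c\lambda)^2 .
\end{equation}
\end{proposition}

\begin{proof}
The identity \eqref{df} is the sum of \eqref{cubic-id} and \eqref{division}. Part (a) is read off from \eqref{b}, \eqref{d} and \eqref{division}. Each correction to the density has two inputs of frequency $\gtrsim\lambda$. Estimating these in $L^2_x$ and the others in $L^\infty_x$ gives the first bound in \eqref{Q}. Finally, $R_1$ consists of a quartic form of size $\lambda^{1-\alpha}$ which satisfies \eqref{ratio}, and of quintic forms of size $\lambda^{1-2\alpha}$. The bound for $Q_m$ then follows from Lemma~\ref{l:bounds}(a).
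\end{proof}

Integrating \eqref{df} with $m=\phi_j(\xi)\phi_j(\eta)$ proves \eqref{increment} for $k=2$.

\subsection{The quartic flux on the diagonal}
For a symbol $a$ of even degree, let $a^\Delta(\xi_0)$ be the sum of its values at all points which have half of their coordinates equal to $\xi_0$ and the other half equal to $-\xi_0$. We introduce the coefficient
\begin{equation}\label{g}
g(\xi)=\frac{\xi}{\omega'(\xi)}-\frac{\xi^2}{\omega(2\xi)-2\omega(\xi)}=\xi^{1-\alpha}\Big(\frac1{1+\alpha}-\frac1{2^{1+\alpha}-2}+o(1)\Big),\qquad\xi\to\infty .
\end{equation}
Its two terms describe the mean flow and the second harmonic. Since $2^{1+\alpha}-2>1+\alpha$ for $\alpha>1$, we have $g(\xi)\approx\xi^{1-\alpha}$, and in particular $g$ is positive.

\begin{lemma}\label{l:diag}
Let $\xi_0\in[0.99\lambda,1.01\lambda]$, and assume that $m(\xi_0,\xi_0)=0$. Then, with $m'=(\partial_\xi+\partial_\eta)m(\xi_0,\xi_0)$, we have
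\[
f^\Delta(\xi_0)-\omega'(\xi_0)e^\Delta(\xi_0)=\tfrac12g(\xi_0)m' .
\]
\end{lemma}

\begin{proof}
We evaluate the forms in \eqref{division}, as multilinear expressions, on
\[
u=e^{i(\xi_0+\epsilon)x}+e^{-i(\xi_0-\epsilon)x},
\]
and extract the coefficient of $e^{4i\epsilon x}$. Here $\Xi=4\epsilon$ and $\Omega_4=4\epsilon\omega'(\xi_0)+o(\epsilon)$. Hence, if $R(\epsilon)$ is the coefficient in $R[u]$, the quantity we seek is the limit of $R(\epsilon)/(4i\epsilon)$. We compute the three terms in \eqref{R} modulo $o(\epsilon)$.

The first one vanishes, as $u_<=0$. In $\cN d$ only the low frequency slot contributes, through the component $-2i\epsilon e^{2i\epsilon x}$ of $-\partial_xu^2/2$. Since $s(0,\xi_0,\xi_0)=-\xi_0m'$, the contribution is
\[
2i\epsilon\,\xi_0m'/\omega'(\xi_0).
\]
Next let $D_0=\omega(2\xi_0)-2\omega(\xi_0)$, so that $b(-\xi_0,2\xi_0)=-\xi_0/(2D_0)$. Then
\[
\cC=\big(i\xi_0^2/D_0+o(1)\big)e^{i(\xi_0+3\epsilon)x},\qquad m(\xi_0+3\epsilon,\xi_0-\epsilon)=\epsilon m'+o(\epsilon).
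\]
Thus $-m\la\cC,u\ra$ contributes $-i\epsilon\xi_0^2m'/D_0$. The contribution of the conjugate form is obtained by conjugating and changing the sign of $\epsilon$, so it is the same. Altogether $R(\epsilon)=2i\epsilon g(\xi_0)m'+o(\epsilon)$.
\end{proof}

\subsection{The low frequency density}
We have no space-time bounds for the interactions of the low frequencies among themselves. They are eliminated by the exact conservation law
\begin{equation}\label{exact}
\partial_tu^2=\partial_x\Big(V\la u,u\ra-\frac{2\iota}{k+1}u^{k+1}\Big).
\end{equation}

\begin{proposition}\label{p:low}
Let $\mu=\lambda_{j_0}$ and $u_\lo=S_{j_0}u$. Then there is a density $\rho^\sharp$ so that
\[
\partial_t\rho^\sharp=\partial_xF_\rho+Q_\rho,\qquad\|\rho^\sharp\|_{L^\infty L^1}\lesssim1,\qquad\|Q_\rho\|_{L^1}\lesssim\mu^{1-\alpha-2\sigma}Z(c\mu)^2 .
\]
The differences $\rho^\sharp-u_\lo^2$ and $F_\rho-V\la u_\lo,u_\lo\ra+\frac23u^3$ are sums over $l>j_0$ of forms with the degrees and sizes in Proposition~\ref{p:window}(a) for $\lambda=\lambda_l$, supported where $\max_i|\xi_i|\gtrsim\lambda_l$.
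\end{proposition}

\begin{proof}
We write
\[
u_\lo^2=u^2-\sum_{l>j_0}m_l\la u,u\ra,\qquad m_l=S_l(\xi)S_l(\eta)-S_{l-1}(\xi)S_{l-1}(\eta).
\]
On the support of $m_l$ we have $\max\{|\xi|,|\eta|\}\in[\lambda_{l-1},\lambda_{l+1}]$. Using a smooth even cutoff in $\xi-\eta$, we split $m_l$ into two parts.

The first part is supported in $|\xi-\eta|\leq\lambda_l/400$. As $u$ is real and $m_l$ is even and symmetric, the corresponding density is that of a window symbol at frequency $\lambda_l$. We replace it by its modified version from Proposition~\ref{p:window}.

The second part is supported in $|\xi-\eta|\geq\lambda_l/800$, and we leave it unchanged. The nonlinear part of its time derivative has size $\lambda_l$ and output frequency $|\Xi|\gtrsim\lambda_l$. It is therefore the $x$ derivative of a form of size $O(1)$, which we include in the flux.

We now subtract these identities from \eqref{exact}. The quadratic fluxes telescope to $V\la u_\lo,u_\lo\ra$, and the bounds follow by summing \eqref{Q} over $l$. All series converge because $u$ is smooth.
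\end{proof}

\section{Interaction estimates}\label{s:mor}

In this section we prove \eqref{recursion} for $k=2$. We fix $j$, and write $\lambda=\lambda_j$, $Z=Z(c^3\lambda)$ and $Y=Y(c^3\lambda)$. The two estimates we need are as follows.

\begin{proposition}\label{p:mor}
For $k=2$ we have
\begin{align}
X_j^2&\lesssim1+ZY+\lambda^{-\gamma}Z^2,\label{X}\\
Y_j^2&\lesssim1+\lambda^{-\gamma}Z^2.\label{Y}
\end{align}
\end{proposition}

The term $ZY$ has no gain, so it is essential that it does not appear in \eqref{Y}. Applying \eqref{Y} at all frequencies above $c^3\lambda$ gives $Y\lesssim1+\lambda^{-\gamma/2}Z(c^6\lambda)$. Substituting this in \eqref{X} and taking the supremum over $j$, we obtain \eqref{recursion}.

\subsection{The interaction identities}\label{s:id}
For two densities which satisfy $\partial_tA=\partial_xF_A+Q_A$, and similarly for $A'$, we set
\[
\cI(A,A')=\iint_{x>x'}A(x)A'(x')\,dxdx' .
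\]
Then
\begin{equation}\label{dI}
\frac d{dt}\cI(A,A')=\int AF_{A'}-F_AA'\,dx+\cI(Q_A,A')+\cI(A,Q_{A'}).
\end{equation}
Let $M_i^\sharp$ and $P_i^\sharp$ be the modified densities associated to the symbols
\[
m_M=\phi_i(\xi)\phi_i(\eta),\qquad m_P=\varpi\,\phi_i(\xi)\phi_i(\eta),\qquad\varpi=\frac{\xi+\eta}{2\lambda}.
\]
Below, one of the two densities is always $M_j^\sharp$ or $P_j^\sharp$. By \eqref{Q} and Proposition~\ref{p:low}, the boundary terms and the source terms in the time integral of \eqref{dI} are then $O(\mathcal E)$, where
\[
\mathcal E=\lambda^{-2\sigma}(1+\lambda^{1-\alpha}Z^2).
\]
We use $\cT$ to denote the sum of all the terms of degree at least five.

\medskip
{\em 1. A window and the low frequencies.} We take $j_0=j-J$ in Proposition~\ref{p:low}, and use the functional $\cI(\rho^{\sharp,y},M_j^\sharp)$. The quartic term in \eqref{dI} is
\[
\int(u_\lo^y)^2\,V\la v_j,v_j\ra-V\la u_\lo^y,u_\lo^y\ra\,|v_j|^2\,dx .
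\]
On the frequency support of $v_j$, the symbol $V-\omega'(\lambda)$ has size $O(\kappa\lambda^\alpha)$. On that of $u_\lo$, the symbol $V$ has size $O(c^\alpha\lambda^\alpha)$. The constants in these two bounds depend only on $p$. The time integral of the quartic term is therefore
\[
\omega'(\lambda)\|v_ju_\lo^y\|_{L^2}^2+O\big((\kappa+c^\alpha)\lambda^\alpha\big)\sup_{y'}\|v_ju_\lo^{y'}\|_{L^2}^2 .
\]
We take the supremum over $y$, and absorb the error by choosing $c$ and $\kappa$ small. This gives
\begin{equation}\label{low-id}
\lambda^\alpha\sup_y\|v_ju_\lo^y\|_{L^2}^2\lesssim\mathcal E+\sup_y\Big|\iint\cT\,dxdt\Big| .
\end{equation}

\medskip
{\em 2. Two comparable windows.} For $j-J<i\leq j$ we start from the functional
\[
\cI(M_j^\sharp,P_i^{\sharp,y})-\cI(P_j^\sharp,M_i^{\sharp,y}).
\]
We use the variables $(\xi,\eta)$ for the window $j$ and $(\xi',\eta')$ for the window $i$, and mark functions of the latter by a prime. The quartic term in \eqref{dI} is the integral of the form with symbol $(V-V')(\varpi-\varpi')$, applied to $v_j,\bar v_j,v_i^y,\bar v_i^y$. Only the hyperplane $\Xi=0$ matters, and there we set
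\[
h=\xi-\eta=\eta'-\xi',\qquad q=\xi-\eta'=\eta-\xi' .
\]
With $G$ as in \eqref{Omega4} we have
\begin{equation}\label{main-symbol}
(V-V')(\varpi-\varpi')=\lambda^{-1}q^2G,\qquad\Omega_4=hqG .
\end{equation}
To turn this into an exact square, let
\[
\Gamma(\xi,\eta')=\Big(\int_0^1\omega''(\eta'+\tau(\xi-\eta'))\,d\tau\Big)^{1/2}\approx\lambda^{\frac{\alpha-1}2}.
\]
The symbols $G$ and $\Gamma(\xi,\eta')\Gamma(\eta,\xi')$ agree when $h=0$. So their difference equals $hr$, with $r$ smooth and of size $\lambda^{\alpha-2}$. We add to our functional the real part of
\[
I_4=\int\frac{iqr}{\lambda G}[v_j,\bar v_j,v_i^y,\bar v_i^y]\,dx .
\]
This form has size $\lambda^{-1}$, so $I_4=O(\lambda^{-2\sigma})$. By \eqref{main-symbol}, the linear part of its time derivative has the symbol $-\lambda^{-1}q^2hr$. The nonlinear part $\cN I_4$ has degree $k+3$ and size $O(1)$, and we include it in $\cT$. The resulting identity is
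\begin{equation}\label{comp-id}
\lambda^{-1}\big\|\partial_x\Gamma\la v_j,v_i^y\ra\big\|_{L^2}^2+\iint\cT\,dxdt=O(\mathcal E).
\end{equation}
The symbol $\Gamma^{-1}$ has size $\lambda^{(1-\alpha)/2}$. Thus \eqref{low-id} and \eqref{comp-id} combine to give
\begin{equation}\label{X-id}
X_j^2\lesssim1+\lambda^{1-\alpha}Z^2+\lambda^{2\sigma}\sup\Big|\iint\cT\,dxdt\Big|,
\end{equation}
where the supremum is over both types of functionals, and over $i$ and $y$.

\subsection{Proof of the bilinear estimate \eqref{X}}
By Propositions~\ref{p:window} and~\ref{p:low}, the terms of degree $n$ in $\cT$ have size $\lambda^{\alpha(5-n)}$, with $5\leq n\leq9$, and are supported where $\max|\xi_l|\geq\lambda/40$. A term of degree six contains either a quadratic factor, or a cubic factor from the window $j$. In both cases $\min|\xi_l|\lesssim\lambda$. Hence Lemma~\ref{l:bounds}(b) applies, and its factor $(\lambda/\nu)^\gamma$ allows us to sum the series in Proposition~\ref{p:low}. We obtain
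\[
\Big|\iint\cT\,dxdt\Big|\lesssim\lambda^{-2\sigma}(ZY+\lambda^{-\alpha}Z^2),
\]
and \eqref{X} follows from \eqref{X-id}.

\subsection{Proof of the $L^6$ estimate \eqref{Y}}
We use \eqref{comp-id} with $i=j$ and $y=0$, and discard the first term, which is nonnegative. Now $\cT$ consists of $\Re\cN I_4$ and of the terms of degree at least five in
\begin{equation}\label{MP}
2(M_j^\sharp F_P-P_j^\sharp F_M),
\end{equation}
where $F_M$, $F_P$ are the two fluxes. It suffices to show that
\begin{equation}\label{L6-claim}
\iint\cT\,dxdt=\|\varrho(D)u\|_{L^6}^6+O(\lambda^{-2\sigma-\gamma}Z^2),\qquad\varrho=(g/\lambda)^{1/6}\phi_j^{2/3}.
\end{equation}
Indeed, since $\phi_j^{1/3}$ is smooth and $g\approx\lambda^{1-\alpha}$, we have
\[
\|\varrho(D)u\|_{L^6}^6\gtrsim\lambda^{-\alpha}\|v_j\|_{L^6}^6=\lambda^{-2\sigma}Y_j^2 .
\]
The terms of degree at least seven are acceptable errors by Lemma~\ref{l:bounds}(b). We consider the others in turn.

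\medskip
{\em 1. The terms of degree five.} We claim that, under the integral, each of them is an average of total mass $O(1)$ of products of two factors. The first is a null pair $\lambda^{-1}\partial_x(v_l\bar v_{l'})$, with translated windows of frequency $\approx\lambda$. The second is a trilinear form as in Lemma~\ref{l:bounds}(c). Given this, \eqref{pair} and Lemma~\ref{l:bounds}(c) yield the bound $\lambda^{-\alpha-2\sigma}Z^2$. There are three types of terms.

The terms which contain $B$ arise from the quartic form \eqref{main-symbol}, with $B$ in one of its four slots. One of the two expressions $\xi-\eta'$ and $\eta-\xi'$ for $q$ does not involve this slot, and it provides the null pair. What remains is a window at frequency $\lambda$ together with the two inputs of $B$, whose frequencies add up to a number in $[0.98\lambda,1.02\lambda]$. Among these three frequencies the smallest modulus is at most $0.6$ times the largest, as required.

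The same argument applies to $\cN I_4$, whose symbol also has the factor $q$, with $\partial_xu^2$ in place of $B$.

The remaining terms come from $d$ and $Vd-\psi m$. By \eqref{sharp} their symbol is
\[
2(V-V')(m_M'd_P-m_P'd_M)-2\psi\,m_Mm_M'(\varpi-\varpi').
\]
Both $V-V'$ and $\varpi-\varpi'$ are combinations of $\xi-\eta'$ and $\eta-\xi'$ with smooth coefficients, which gives the null pair. The three factors which are left include one of frequency at most $\lambda/10$ and one of frequency at least $0.89\lambda$.

\medskip
{\em 2. The terms of degree six.} Let $\Theta$ be an even cutoff which equals $1$ for $0.9\lambda\leq|\xi|\leq1.1\lambda$ and is supported in $0.8\lambda\leq|\xi|\leq1.2\lambda$. We split the sextic form as $\cT_6'+\cT_6''$, where $\cT_6'$ is obtained by applying $\Theta(D)$ to all the inputs.

The cubic terms in \eqref{sharp} vanish when their inputs have nearly the same frequency modulus. All other terms of degree six contain a quadratic factor, which is localized in the support of $\phi_j$. Hence $\cT_6''$ contains no flat monomials, in the terminology of the Appendix, and it is $O(\lambda^{-\alpha-2\sigma}Z^2)$ by Lemma~\ref{l:bounds}(b).

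On the support of the cutoffs $\Theta$, the forms $B$, $d$ and $R-R_0$ all vanish. So the symbol of $\cT_6'$ is the product of these cutoffs with
\[
2\big(m_M\otimes f_P+e_M\otimes Vm_P-m_P\otimes f_M-e_P\otimes Vm_M\big),
\]
and its $\|\cdot\|_\theta$ norm is $O(\lambda^{-\alpha})$. We compute its diagonal value at $\xi_0$, which is zero unless $\xi_0$ is in the support of $\phi_j$. The construction is linear in $m$, so the expression \eqref{MP} does not change if $m_P$ is replaced by $\tilde m=m_P-(\xi_0/\lambda)m_M$. This symbol vanishes at $(\xi_0,\xi_0)$, where $(\partial_\xi+\partial_\eta)\tilde m=\phi_j(\xi_0)^2/\lambda$. Lemma~\ref{l:diag} then shows that
\[
(\cT_6')^\Delta(\xi_0)=2\phi_j(\xi_0)^2\big(\tilde f^\Delta-\omega'\tilde e^\Delta\big)(\xi_0)=\lambda^{-1}g(\xi_0)\phi_j(\xi_0)^4=\varrho(\xi_0)^6 .
\]
This is also the diagonal value of the form $|\varrho(D)u|^6$. Applying Lemma~\ref{l:null} to the difference, we obtain \eqref{L6-claim}. The proof of Proposition~\ref{p:mor} is complete.

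\section{Higher powers}\label{s:high}

Here we prove Proposition~\ref{p:key} for $k\geq4$. No sign condition is needed, because the $L^8$ norm can take over the role of the $L^6$ norm. The inequality $\|\rho\|_{L^4_x}^2\lesssim\|\rho_x\|_{L^2_x}\|\rho\|_{L^1_x}$, applied to $\rho=|v_j|^2$, gives
\begin{equation}\label{L8}
\|v_j\|_{L^8}^4\lesssim\lambda_j^{1-2\sigma}\lambda_j^{-\sigma-\frac\alpha2}X_j\leq\lambda_j^{-\sigma-\frac\alpha2}X_j .
\end{equation}
Thus a product of four comparable windows satisfies the same $L^2$ bound as the pairs in \eqref{pair}. By Lemma~\ref{l:types}, a balanced monomial of degree $n\geq5$ at frequency $N$ then obeys
\begin{equation}\label{good}
\|\mathcal M\|_{L^1}\lesssim N^{-\alpha-2\sigma}Z(N/2n)^2,
\end{equation}
with only two exceptions: clustered monomials of degree five, and flat monomials of degree six.

\begin{proposition}\label{p:high}
Let $k\geq4$. For each window symbol $m$ at frequency $\lambda$ there is a density $m^\sharp$ which satisfies \eqref{df} and \eqref{Q}. The difference $m^\sharp-m\la u,u\ra$ is a quintic form of size $\lambda^{-\alpha}$, supported at frequencies $\approx\lambda$. The difference $F_m-(Vm)\la u,u\ra$ is a sum over $\lambda_l\geq\lambda/50$ of forms of degree at least five and size $O(1)$, supported where $\max_i|\xi_i|\gtrsim\lambda_l$.
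\end{proposition}

\begin{proof}
Let $R$ be the symmetrized symbol of $\cN m\la u,u\ra$, which has degree $k+1$. It is odd, we have $\|R\|\lesssim\lambda$ and $\|\nabla R\|\lesssim1$, and on its support one of the $|\xi_l|$ lies in $[0.99\lambda,1.01\lambda]$. We decompose $R[u]$ as in \eqref{levels}, and first deal with the exceptional balanced terms.

\medskip
{\em 1. Flat terms, $k=5$.} Here all frequencies are close to $\pm\lambda$. Being odd and symmetric, $R$ vanishes at the points $(\xi,-\xi,\xi,-\xi,\xi,-\xi)$. By Taylor's formula it is a combination, with coefficients of size $O(1)$, of sums of one positive and one negative frequency. Each term is thus $\lambda$ times an average of products of a null pair with four windows. By \eqref{pair} and \eqref{L8} it can be placed in $Q_m$.

\medskip
{\em 2. Clustered terms, $k=4$, with two signs of each kind in the cluster.} We write the frequencies as $(\xi,-\eta,\xi',-\eta',\zeta)$, where the first four are close to $\pm N$, with $N\gtrsim\lambda$, and $|\zeta|\leq N/5$. The symbol $R$ vanishes at $(\xi,-\xi,\xi,-\xi,0)$, and $\zeta=\Xi-(\xi-\eta)-(\xi'-\eta')$. Taylor's formula expresses $R$ as a combination, with coefficients of size $O(1)$, of $\Xi$ and of sums of one positive and one negative frequency from the cluster. The multiple of $\Xi$ goes into the flux. Each of the other terms is $N$ times an average of products of a null pair, a separated pair and a bounded factor. Its $L^1$ norm is $O(N^{1-\alpha-2\sigma}Z(c\lambda)^2)$, which can be summed over $N\gtrsim\lambda$.

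\medskip
{\em 3. The remaining clustered terms, $k=4$.} If the cluster has frequency $\nu$, then its four frequencies add up to approximately $\pm r\nu$, with $r=2$ or $r=4$. As the monomial is balanced, the fifth frequency has the opposite sign and modulus between $0.9r\nu$ and $1.2r\nu$. In particular $\nu\approx\lambda$. Since $(0.9r)^{1+\alpha}>1.6r$, we have $|\Omega_5|\approx\lambda^{1+\alpha}$. We remove these terms by adding to the density the form $e$ with symbol $iR/\Omega_5$, applied to the same windows. It has size $\lambda^{-\alpha}$, and generates the new source $\cN e[u]$, of degree eight and size $\lambda^{1-\alpha}$.

\medskip
Let $R_1$ be the sum of $\cN e[u]$ and of all the other terms in $R[u]$. We place $\partial_x^{-1}(1-\bP)R_1$ in the flux and $\bP R_1$ in $Q_m$. The projection $\bP$ annihilates the unbalanced monomials, and the rest satisfy \eqref{good}. Summing over $N\gtrsim\lambda$, and taking real parts throughout, completes the proof.
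\end{proof}

The bound \eqref{increment} follows at once. The proof of Proposition~\ref{p:low} also carries over, with the flux in \eqref{exact} now of degree $k+1\geq5$. The computations in Section~\ref{s:id} use only \eqref{df}, \eqref{Q} and the quadratic parts of the densities and fluxes, so \eqref{X-id} remains valid.

All terms in $\cT$ now have degree between $7$ and $k+9$, and size $O(1)$. Only their balanced monomials contribute to the integral, and these satisfy \eqref{good}, with $N\gtrsim\lambda$. The series in Propositions~\ref{p:low} and~\ref{p:high} converge, since their terms of index $l$ involve only $N\gtrsim\lambda_l$. We conclude that
\[
X_j^2\lesssim1+\lambda_j^{1-\alpha}Z(c^3\lambda_j)^2,
\]
which implies \eqref{recursion}.

\section{Proof of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We write $\ell=\sqrt{\log(3+T)}$, and use $A$ for constants which depend only on $p$, $k$ and $\sigma$. In the first two steps we assume \eqref{K}.

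\medskip
{\em 1. Solving the recursion.} Let $c_1=c^6$. For $\lambda\geq\Lambda\geq\lambda_*$, the bound \eqref{recursion} and the inequality $Z\leq\Lambda^{\gamma/2}+\Lambda^{-\gamma/2}Z^2$ give
\[
Z(\lambda)^2\leq C_1\big(\Lambda^{\gamma/2}+\Lambda^{-\gamma/2}Z(c_1\lambda)^2\big),\qquad C_1=K^A .
\]
We choose $\Lambda=\lambda_*(2C_1)^{4/\gamma}e^\ell$. Then
\begin{equation}\label{contract}
Z(\lambda)^2\leq C_1\Lambda^{\gamma/2}+\tfrac12\Lambda^{-\gamma/4}Z(c_1\lambda)^2,\qquad\lambda\geq\Lambda .
\end{equation}
By \eqref{crude} we have $Z(c_1\Lambda)^2\leq Z(\Lambda)^2+O(T\Lambda^\alpha)$. Since $Z(\Lambda)$ is finite, \eqref{contract} with $\lambda=\Lambda$ yields
\[
Z(\Lambda)^2\lesssim(3+T)\Lambda^\alpha .
\]
Iterating \eqref{contract} we obtain
\[
Z(c_1^{-n}\Lambda)^2\lesssim\Lambda^{\gamma/2}+\Lambda^{-n\gamma/4}(3+T)\Lambda^\alpha .
\]
We take $n=\lceil4(\alpha+\ell)/\gamma\rceil$. As $\Lambda^\ell\geq e^{\ell^2}=3+T$, the last term is at most $1$. Therefore
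\[
Z(c\lambda)^2\lesssim\lambda^{\gamma/2},\qquad\lambda\geq K^Ae^{A\ell}.
\]
Since $\gamma\leq\alpha-1$, from \eqref{increment} we get
\begin{equation}\label{frozen}
\Big|\|v_j(t)\|_{L^2_x}^2-\|v_j(0)\|_{L^2_x}^2\Big|\leq K^A\lambda_j^{-2\sigma-\gamma/2},\qquad\lambda_j\geq K^Ae^{A\ell}.
\end{equation}

\medskip
{\em 2. A gain of regularity.} Let $\sigma<\sigma'\leq\sigma+\gamma/5$. We multiply \eqref{frozen} by $\lambda_j^{2\sigma'}$ and sum over $j$, using \eqref{K} for the frequencies below the threshold. This gives
\begin{equation}\label{gain}
\sup_{t\in[0,T]}\|u(t)\|_{H^{\sigma'}}\leq A\|u_0\|_{H^{\sigma'}}+K^Ae^{A\ell}.
\end{equation}

\medskip
{\em 3. Conclusion.} We start with $\sigma=\alpha/2$ and $K=E+2$, and apply \eqref{gain} finitely many times to reach $\sigma'=s$. A bound of the form $Ce^{C\ell}$ for $K$ keeps this form at each step, so we obtain \eqref{main-a}.

For \eqref{main-b} we use \eqref{frozen} with $\sigma=s$ and $K=Ce^{C\ell}$. After increasing the constant in the lower bound for $N$, we may assume that $N$ is above the threshold in \eqref{frozen}. Summing over $\lambda_j\geq3N/2$ we find
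\[
\|1_{|D|\geq2N}u(t)\|_{H^s}^2\leq A\|1_{|D|\geq N}u_0\|_{H^s}^2+K^AN^{-\gamma/2}.
\]
Increasing this constant once more, we have $K^A\leq N^{\gamma/4}$. Then \eqref{main-b} holds with $\delta=\gamma/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:global}]
Since $p(D)\partial_x$ is skew-adjoint, the classical energy method gives a unique local solution in $C(H^\infty)$, which can be continued as long as its $H^2$ norm stays bounded. Under \eqref{coercive}, the conservation laws bound its $H^{\alpha/2}$ norm in terms of $\|u_0\|_{H^{\alpha/2}}$. By Theorem~\ref{t:main} the $H^2$ norm is bounded on bounded time intervals, so the solution is global. The estimate is \eqref{main-a} with $T=t$, and negative times follow from the symmetry $(t,x)\to(-t,-x)$.
\end{proof}

\appendix

\section{Multilinear estimates}

\subsection{Monomials}
A \emph{monomial} of degree $n$ at frequency $N=\lambda_j$ is a product of translates of $n$ factors. These are chosen among $S_{j-J}u$ and the windows $v_i,\bar v_i$ with $j-J<i\leq j$, and at least one of them is $v_j$ or $\bar v_j$. By telescoping, a form which vanishes when all the frequencies are small can be written as
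\begin{equation}\label{levels}
a[u]=\sum_j\big(a[S_ju]-a[S_{j-1}u]\big)=\sum_j\sum a[g_1,\dots,g_n].
\end{equation}
For each $j$ the inner sum has $O(1)$ terms, and each term is an average of monomials at frequency $\lambda_j$, with total mass at most $\|a\|$. We discard the terms for which $a$ vanishes on the product of the frequency supports.

A monomial is \emph{balanced} if the sum of the frequency supports of its factors meets $[-N/10,N/10]$. An unbalanced monomial has integral zero in $x$, and is annihilated by $\bP$ if $N\geq\lambda/50$.

We assign the index $j-J$ to $S_{j-J}u$. Two factors form a \emph{separated pair} if one is a window with $\lambda_i\geq N/2n$ and the other has index at most $i-3$. A \emph{null pair} is an expression $N^{-1}\partial_x(v_i\bar v_{i'})$, with translated windows and $\max\{\lambda_i,\lambda_{i'}\}\geq N/2n$. In both cases we have
\begin{equation}\label{pair}
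\|\text{pair}\|_{L^2}\lesssim N^{-\sigma-\frac\alpha2}Z(N/2n).
\end{equation}
For null pairs this is the definition of $X_i$. For two windows with $i'\leq i-3$, the product $v_i\bar v_{i'}$ has frequency $\gtrsim N$, so the derivative in $X_i$ can be removed; conjugating one factor does not affect the $L^2$ norm. Finally, $S_{j-J}u$ is the sum of $S_{i-J}u$ and of $O(1)$ such windows.

\begin{lemma}\label{l:types}
A balanced monomial of degree $4\leq n\leq k+9$ is of one of the following types:
\begin{itemize}
\item[(i)] It contains two disjoint separated pairs.
\item[(ii)] It is \emph{clustered}: it is the product of a separated pair and of $n-2$ windows of frequency at least $N/3n$, and all but one of its factors are windows whose indices differ by at most $2$.
\item[(iii)] It is \emph{flat}: all factors are windows whose indices differ by at most $2$. Then $n$ is even, and half of the frequencies are positive.
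\end{itemize}
If $n=4$, then in cases (ii) and (iii) we have $\max|\xi_l|\leq4\min|\xi_l|$ on the frequency supports.
\end{lemma}

\begin{proof}
Let $j=i_1\geq\dots\geq i_n$ be the indices. Since the monomial is balanced we have $\lambda_{i_2}\geq N/2n$, so all indices which are at least $i_2-2$ belong to windows. If $i_{n-1}\leq i_1-3$ and $i_n\leq i_2-3$, then we are in case (i). Otherwise, either the first $n-1$ or the last $n-1$ indices differ by at most $2$. If $i_n\leq i_1-3$, then the first and the last factor form a separated pair, and we are in case (ii). If not, then all frequencies are close to $\pm N$, and their sum can be small only if the signs are evenly split.

For $n=4$, three of the frequencies are close to $\pm\nu$ for some $\nu$, so their sum is close to $\pm\nu$ or $\pm3\nu$. The fourth frequency then has modulus between $0.85\nu$ and $3.4\nu$.
\end{proof}

\subsection{Bounds for the quadratic equation}
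In the last two lemmas $k=2$, and we write $Z=Z(c\lambda)$ and $Y=Y(c\lambda)$. All forms are assumed to be supported where $\max|\xi_l|\geq\lambda/40$.

\begin{lemma}\label{l:bounds}~

a) Let $a$ have degree $n=4$ or $n=5$ and size $\lambda^{1-\alpha(n-3)}$. If $n=4$, assume that $\max|\xi_l|\geq8\min|\xi_l|$ on its support. Then
\[
\|\bP a[u]\|_{L^1}\lesssim\lambda^{1-2\alpha-2\sigma}Z^2 .
\]

b) Let $a$ have degree $5\leq n\leq9$ and size $\lambda^{\alpha(5-n)}$, and be supported where $\max|\xi_l|\gtrsim\nu\gtrsim\lambda$. If $n=6$, assume that $\min|\xi_l|\lesssim\lambda$ on its support. Then
\[
\Big|\iint a[u]\,dxdt\Big|\lesssim(\lambda/\nu)^\gamma\lambda^{-2\sigma}(ZY+\lambda^{-\alpha}Z^2).
\]
The term $ZY$ can be omitted if $n\geq7$, or if $n=6$ and there are no flat monomials.

c) Let $a$ be trilinear, of size $O(1)$, and supported where $\min|\xi_l|\leq0.6\max|\xi_l|$. Then
\[
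\|a[u]\|_{L^2}\lesssim\lambda^{-\sigma-\frac\alpha2}Z .
\]
\end{lemma}

\begin{proof}
We use \eqref{levels}. In (a) and (b) only balanced monomials matter. We estimate separated pairs by \eqref{pair}, three or six windows in $L^6$, and all other factors in $L^\infty$. For the three types in Lemma~\ref{l:types}, this gives the following bounds in $L^1$:
\[
\begin{aligned}
&\text{(i)}&&N^{-\alpha-2\sigma}Z^2,\\
&\text{(ii)}&&N^{-2\sigma}ZY,&&n\geq5,\\
&\text{(iii)}&&N^{\alpha-2\sigma}N^{(n-6)(\frac12-\sigma)}Y^2,&&n=6,8 .
\end{aligned}
\]
In (a), only type (i) occurs for $n=4$, and only types (i) and (ii) for $n=5$. It remains to sum over $N\gtrsim\lambda$.

In (b), types (i) and (ii) are summed over $N\gtrsim\nu$. Type (ii) yields the term $ZY$ when $n=5$, and gains a factor $\lambda^{-\alpha}$ when $n\geq6$. Flat monomials with $n=6$ occur only for $N\approx\lambda$, and contribute $\lambda^{-2\sigma}Y^2$. For $n=8$ they contribute $\lambda^{-3\alpha}N^{\alpha+1-4\sigma}Y^2$, which is acceptable because $4\sigma-\alpha-1\geq\alpha-1\geq\gamma$ and $2\sigma>1$.

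In (c), every monomial is the product of a separated pair and a bounded factor, so we simply sum \eqref{pair} over $N$.
\end{proof}

\begin{lemma}\label{l:null}
Let $a$ be a symbol of degree six, supported where all $|\xi_l|\in[0.8\lambda,1.2\lambda]$, with $\|a\|_\theta\lesssim\lambda^{-\alpha}$ and $a^\Delta\equiv0$. Then
\[
\Big|\iint a[u]\,dxdt\Big|\lesssim\lambda^{-2\sigma-\theta/2}Z^2 .
\]
\end{lemma}

\begin{proof}
Only configurations with three positive and three negative frequencies can have $\Xi=0$. After relabeling, we may assume that a single symbol $a(\vec\xi)$, with $\vec\xi=(\xi_1,-\eta_1,\dots,\xi_3,-\eta_3)$, is applied to $U,\bar U,\dots,U,\bar U$, where $U$ is a sum of $O(1)$ windows $v_i$ with $\lambda_i\approx\lambda$. By hypothesis it vanishes at $\vec\xi_*=(\xi_1,-\xi_1,\dots,\xi_1,-\xi_1)$. Thus
\[
a(\vec\xi)=\int\big(e^{-iy\cdot\vec\xi}-e^{-iy\cdot\vec\xi_*}\big)\,d\mu(y).
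\]
The region $\lambda|y|>\lambda^{1/2}$ contributes a symbol of size $\lambda^{-\alpha-\theta/2}$. Estimating all factors in $L^6$, we get the bound $\lambda^{-2\sigma-\theta/2}Y^2$.

In the remaining region we apply Taylor's formula to the exponential. The components of $\vec\xi-\vec\xi_*$ are sums of differences $\pm(\xi_l-\eta_{l'})$. So this part of the symbol is a combination of the factors $(\xi_l-\eta_{l'})/\lambda$, with coefficients of size $\lambda^{\frac12-\alpha}$. We estimate the null pair by \eqref{pair}, three factors in $L^6$ and the last one in $L^\infty$. This gives $\lambda^{\frac12-\alpha-2\sigma}ZY$, which suffices.
\end{proof}

\end{document}
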